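\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\epsilon}
\newcommand{\les}{\lesssim}
\newcommand{\jp}[1]{\langle #1\rangle}

\title{Landau damping on the real line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove nonlinear Landau damping for the Vlasov--Poisson system on $\RR_x\times\RR_v$, without screening or confinement, near the Poisson equilibrium. Asymptotic stability of this equilibrium was known in dimensions three and two. On the line, the electric field is not even integrable in time. For small neutral Gevrey perturbations, which may be compactly supported, we show that the field is an explicit plasma oscillation of size $1/t$ plus a faster remainder. Its amplitude is determined exactly by the initial dipole moment and total current. The distribution function scatters along modified trajectories. The proof combines (1) a wave equation for the field with sources in derivative form, (2) a splitting of the field into an oscillation and a remainder that depends on the speed of the particle, (3) integration of the oscillation along trajectories with both end points fixed, and (4) an iteration in pointwise Gevrey norms that absorbs the loss of derivatives.
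\end{abstract}

\tableofcontents

\section{Introduction}

A localized disturbance of a uniform electron plasma creates an electric field. Whether this field dies out in the absence of collisions is the question raised by Landau \cite{Landau}. Its simplest setting is a disturbance that depends on one space variable, in a plasma that fills the line. This is also the setting in which particles and waves have the least room to spread. To our knowledge, nonlinear damping on the line has not been proved near any nonzero homogeneous equilibrium of the Vlasov--Poisson system. We prove it here for the Poisson equilibrium, and we find the leading term of the nonlinear field.

\subsection{Phase mixing}

For the free transport equation in dimension $d$, the density is
\[
\rho(t,x)=t^{-d}\int f_0\Big(y,\frac{x-y}{t}\Big)\,dy .
\]
It has size $t^{-d}$ and varies on the length scale $t$. Each spatial derivative gains a factor $1/t$ and uses one velocity derivative of the data. For $d\ge2$, the spreading is strong enough to treat many nonlinear problems with finitely many derivatives. For $d=1$, no such argument is known, even near vacuum and with a screened interaction.

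\subsection{Landau damping}

The nonlinear results closest to ours fall into four groups.

\begin{itemize}
\item \emph{Confined plasmas.} On the torus, Mouhot and Villani \cite{MV} proved damping near Penrose stable equilibria; see also \cite{BMM1,GNR}. Analytic or Gevrey regularity is used to control plasma echoes \cite{Bed}.

\item \emph{Screened plasmas in dimension $d\ge2$.} Damping holds with finite regularity, by the works of Bedrossian, Masmoudi and Mouhot \cite{BMM2}, Han-Kwan, T.~T.~Nguyen and Rousset \cite{HKNR1}, and Huang, Q.-H.~Nguyen and Xu \cite{HNX}.

\item \emph{Screened plasmas on the line, near vacuum.} Iacobelli, Rossi and Widmayer \cite{IRW} obtained stability for long times with analytic data. Wei \cite{Wei} obtained global decay with Gevrey data.

\item \emph{Unscreened plasmas.} Ionescu, Pausader, Wang and Widmayer \cite{IPWW} proved damping in $\RR^3$ near the Poisson equilibrium $c_d\jp v^{-d-1}$, and Q.-H.~Nguyen, Wei and Zhang \cite{NWZ} gave a shorter proof. Ionescu and Q.-H.~Nguyen \cite{IN} recently treated the same equilibrium in $\RR^2$, for neutral perturbations. In both dimensions, the solution scatters to free transport.
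\end{itemize}

\subsection{Plasma oscillations}

Without screening, long waves oscillate at the plasma frequency and are only weakly damped \cite{GS,HKNR2}. For the Poisson equilibrium, the mode $k$ evolves like $e^{\pm it-|k|t}$. A localized neutral perturbation therefore produces a linearized field of size $t^{-d}$. When $d=1$, this bound does not even imply that particle velocities stay bounded.

Our starting point is the work of T.~T.~Nguyen \cite{Ng} on the three dimensional relativistic Vlasov--Klein--Gordon system. There, the field is separated into a slowly decaying oscillation and a faster regular part. The waves are faster than all particles, so the oscillation can be integrated along the nonlinear trajectories with no loss of decay. The resulting description of the characteristics is then inserted into a closed equation for the field, whose source is quadratic. We carry this idea over to the line, where every wave is resonant with some particles.

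\subsection{The Vlasov--Poisson system on the line}

We consider
\begin{equation}\label{VP}
\partial_tF+v\,\partial_xF+E\,\partial_vF=0,\qquad \partial_xE=\int_\RR F\,dv-1,\qquad \lim_{|x|\to\infty}E(t,x)=0,
\end{equation}
for $(x,v)\in\RR\times\RR$, near the Poisson equilibrium
\[
\mu(v)=\frac1{\pi(1+v^2)} .
\]
It is convenient to prescribe the data at time $t=1$:
\begin{equation}\label{data}
F(1,x,v)=\mu(v)+f_0(x,v),\qquad \iint f_0\,dx\,dv=0 .
\end{equation}
The neutrality condition is forced by the vanishing of $E$ at both ends of the line.

\subsection{Main results}

Throughout the paper,
\[
\delta=10^{-3},\qquad \sigma=1+\delta .
\]

\begin{theorem}\label{thm}
For each $M\ge1$ there is $\eps_*>0$ with the following property. Let $f_0$ have zero integral and satisfy, for some $\eps_0\le\eps_*$ and all $j,k\ge0$,
\begin{equation}\label{gevrey}
|\partial_x^j\partial_v^kf_0(x,v)|\le\eps_0M^{j+k}(j!\,k!)^\sigma\jp x^{-5-j}\jp v^{-5-k}.
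\end{equation}
Then \eqref{VP}--\eqref{data} has a global classical solution. It is unique among solutions whose field is bounded and Lipschitz in $x$ on bounded time intervals. For all $t\ge1$ and $n\ge0$,
\begin{equation}\label{decay}
|\partial_x^nE(t,x)|\le C_n\eps_0\,t^{1/2}(t+|x|)^{-3/2-n}.
\end{equation}
Moreover $E=E^{osc}+E^r$, where
\begin{equation}\label{asympt}
E^{osc}(t,x)=\frac{a(t)}{t}\,\mu\Big(\frac xt\Big),\qquad \|E^r(t)\|_{L^\infty}\le C\eps_0\,t^{-1-\delta},
\end{equation}
and
\[
a(t)=-\cos(t-1)\iint xf_0\,dx\,dv-\sin(t-1)\iint vf_0\,dx\,dv .
\]
\end{theorem}

Thus the field and the electric energy are $O(t^{-1})$, and the charge density is $O(t^{-2})$. The rate for the field is attained unless the dipole moment and the total current both vanish. The particles behave as follows.

\begin{corollary}\label{cor}
Along every characteristic $(X(t),V(t))$, the velocity has a limit $V_\infty$, and
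\begin{equation}\label{notfree}
\frac d{dt}\big(X-tV\big)=-a(t)\mu(V_\infty)+o(1).
\end{equation}
In particular, if $a\not\equiv0$, the free transport coordinate $X-tV$ converges on no characteristic. Define instead
\[
\mathsf V(t,v)=v-\int_t^\infty E(s,sv)\,ds,\qquad \mathsf X(t,v)=v+\int_1^t\mathsf V(s,v)\,ds .
\]
The first integral converges, and there is a continuous function $F_\infty$ such that, for $(x,v)$ in any compact set,
\[
t\,|\mathsf V-v|+\frac{|\mathsf X-tv|}{\log 2t}+t^{3/4}\,\big|F\big(t,x+\mathsf X(t,v),\mathsf V(t,v)\big)-F_\infty(x,v)\big|\les\eps_0 .
\]
\end{corollary}

Since $\sigma>1$, the class \eqref{gevrey} contains compactly supported functions. It also contains Gaussians times polynomials. We have not optimized $\sigma$. We make no claim for Sobolev data, or for equilibria with thinner tails such as the Maxwellian.

\subsection{Difficulties and main ideas}

\subsubsection*{Langmuir waves.}
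As in \cite{HKNR1,IPWW,Ng}, we subtract from $F-\mu$ the linear response of the background. The conservation laws for the rest give
\[
\big((\partial_t+|\partial_x|)^2+1\big)E=\partial_xS_1+|\partial_x|S_2,
\]
where $S_1,S_2$ consist of velocity moments and of $E^2$. Moment equations and pointwise weights were also used near this equilibrium in \cite{NWZ,IN}. Our goal is to show that $S$ has size $1/t$ and is smooth on the scale $t+|x|$.

\subsubsection*{Particles in an oscillatory field.}
Apart from the contribution of the data, $S$ is quadratic in the impulse $I=\int E(s,X(s))\,ds$ received by a background particle. If the trajectory passes at distance $b$ from the origin of the $(t,x)$ plane, we need $I^2$ to be integrable in $b$. The size of $E$ gives no decay in $b$ at all. Following \cite{Ng}, we write $E=\partial_tW+R$ and use
\begin{equation}\label{key}
E(s,X)=\frac d{ds}\big[W(s,X)\big]+R(s,X)-\dot X\,\partial_xW(s,X).
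\end{equation}
Since $R$ and $\partial_xW$ decay faster than $E$ by one power, this supplies the missing decay.

\subsubsection*{Resonant particles.}
In \cite{Ng} the factor $\dot X$ is bounded. Here it is not, and $\mu$ does not even have a first moment. We let the splitting depend on the speed $p$ of the particle. A wave emitted more than $p$ time units ago has wavelength at least of order $p$, because shorter waves have been damped. Only these waves are placed in $W$.

\subsubsection*{Plasma echoes and loss of derivatives.}
The gain in \eqref{key} costs a derivative. We label trajectories by their two end points, an idea that we take from Wei's work near vacuum \cite{Wei}. Derivatives are generated by a Galilean boost combined with a dilation, which maps straight lines to straight lines. They are summed in the classical formal norms of \cite{LW}. As in \cite{MV,BMM1}, a slowly decreasing radius pays for the lost derivative. For fast particles that is not quite enough, and the missing gain comes from the strict convexity of $x\mapsto(t^2+x^2)^{1/2}$; see Lemma \ref{lem-line}.

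\subsection{Outline of the paper}

\begin{itemize}
\item Section \ref{sec-lin} introduces the norms and estimates the Green function.
\item Section \ref{sec-frame} derives the closed equation for the field.
\item Section \ref{sec-iter} proves the main results from three propositions.
\item Section \ref{sec-char} integrates the field along characteristics.
\item Sections \ref{sec-mom} and \ref{sec-field} prove the three propositions.
\end{itemize}

The constants in $\les$ may depend on $M$, but not on $\eps_0$, on the parameter $\eps$ introduced below, or on the variables.

\section{Linear theory}\label{sec-lin}

\subsection{Gevrey norms}

For $t\ge1$, set
\[
\ell(t,x)=(t^2+x^2)^{1/2},\qquad \omega(t,x)=(t\,\ell(t,x))^{-1/2},\qquad r(t)=r_0(1+t^{-\delta}),\qquad r_0=\frac1{16M}.
\]
For a smooth function $u$ on $\RR$ and $R\ge0$, let
\[
[u]_R(x)=\sum_{n\ge0}\frac{R^n}{n!^\sigma}|u^{(n)}(x)| .
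\]
Let $\fA$ be the space of formal series $A=\sum A_n\theta^n/n!$ with $\|A\|=\sum|A_n|/n!^\sigma<\infty$. We write $\bar A=A_0$ for the constant term. A smooth function of $\theta$ is identified with its Taylor series at $\theta=0$. For a real series $A$, we define $u(A)$ by formal substitution into the Taylor series of $u$ at $\bar A$. In particular, $[u]_R(x)=\|u(x+R\theta)\|$. Derivatives and integrals of series with respect to other variables are taken coefficient by coefficient.

We use three facts, proved in Appendix \ref{app}:
\begin{gather}
\|AB\|\le\|A\|\,\|B\|,\label{G1}\\
\|u(A)\|\le[u]_{\|A-\bar A\|}(\bar A),\label{G2}\\
[u^{(k)}]_{(1-\kappa)R}\le C_k(\kappa^\sigma R)^{-k}[u]_R,\qquad 0<\kappa\le1.\label{G3}
\end{gather}
The analogue of \eqref{G2} holds for functions of two variables, with weights $(j!\,k!)^\sigma$.

Given $e=(e_0,e_1)\in\RR^2$, we deform the $(s,y)$ plane by
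\begin{equation}\label{deform}
y\longmapsto y_\theta=y+\theta(e_0s+e_1y).
\end{equation}
We have $|e_0s+e_1y|\le|e|\,\ell(s,y)$, with equality when $e$ is parallel to $(s,y)$.

\subsection{Green function}

Let
\[
P_\tau(x)+iQ_\tau(x)=\frac1{\pi(\tau-ix)},\qquad \tau>0 .
\]
Then $P_\tau(x)=\tau^{-1}\mu(x/\tau)$ is the kernel of $e^{-\tau|\partial_x|}$, and
\begin{equation}\label{CR}
|\partial_x|P_\tau=\partial_xQ_\tau=-\partial_\tau P_\tau,\qquad \partial_\tau Q_\tau=\partial_xP_\tau .
\end{equation}
For a pair $S=(S_1,S_2)$, write $K_\tau*S=\partial_xP_\tau*S_1+\partial_xQ_\tau*S_2$. The initial field and current are
\[
E_0(x)=\int_{-\infty}^x\int_\RR f_0\,dv\,dy,\qquad j_0(x)=\int_\RR vf_0\,dv .
\]
With $\cB=\partial_t+|\partial_x|$, the solution of
\begin{equation}\label{wave}
(\cB^2+1)E=\partial_xS_1+|\partial_x|S_2,\qquad E(1)=E_0,\qquad\partial_tE(1)=-j_0,
\end{equation}
is
\begin{equation}\label{green}
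E[S](t)=E^{in}(t)+\int_1^t\sin(t-s)\,K_{t-s}*S(s)\,ds,
\end{equation}
where
\begin{equation}\label{Ein}
\begin{gathered}
E^{in}=\cos(t-1)\,U_1+\sin(t-1)\,U_2,\\
U_1=P_{t-1}*E_0,\qquad U_2=\partial_xQ_{t-1}*E_0-P_{t-1}*j_0 .
\end{gathered}
\end{equation}

\subsection{Green function in the physical space}

\begin{lemma}\label{lem-green}
Let $1\le s<t$, $\tau=t-s$, $r_0\le r\le4r_0$ and $q\in\{\frac12,4\}$. Suppose that $[u]_{r\ell(s,y)}(y)\le\ell(s,y)^{-q}$ for all $y$. Let $0<\kappa\le1$, and put $\ell=\ell(t,x)$ and $d=\kappa^\sigma\ell$. Then, for $n\ge1$ and $\Gamma\in\{P,Q\}$,
\begin{equation}\label{green1}
[\partial_x^n\Gamma_\tau*u]_{(1-\kappa)r\ell}(x)\le C_n\int\frac{\ell(s,y)^{-q}\,dy}{(\tau+d+|x-y|)^{n+1}} .
\end{equation}
Moreover $[P_\tau*u]_{r\ell}(x)\les(P_\tau*\ell(s,\cdot)^{-q})(x)$.
\end{lemma}

\begin{proof}
Take $e=(1-\kappa)r(t,x)/\ell$. The deformation \eqref{deform} sends the point $(t,x)$ to $x_\theta=x+\theta(1-\kappa)r\ell$. Changing variables in the convolution, we must bound the norm of
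\[
(\partial_x^n\Gamma_\tau*u)(x_\theta)=(1+e_1\theta)\int(\partial_x^n\Gamma_\tau)(x_\theta-y_\theta)\,u(y_\theta)\,dy .
\]
Put $Z=\tau-i(x-y)$. Then $Z_\theta:=\tau-i(x_\theta-y_\theta)=Z(1+c\theta)$ with $|c|\le|e|\le\frac14$. Hence
\[
\|Z_\theta^{-k}\|\le2^k|Z|^{-k},\qquad \|\log(Z_\theta/d)\|\les1+\big|\log(|Z|/d)\big| .
\]
By \eqref{G2}, $\|u(y_\theta)\|\le\ell(s,y)^{-q}$. If $\tau\ge d/4$, these bounds give \eqref{green1}.

If $\tau<d/4$, insert a smooth cutoff in $y$, equal to $1$ for $|x-y|\le d/8$ and supported in $|x-y|\le d/4$. The outer part is bounded as before. On the support of the cutoff, $\ell(s,y)\approx\ell$. So \eqref{G2} and \eqref{G3} give $\|u^{(k)}(y_\theta)\|\le C_kd^{-k}\ell^{-q}$ there. Up to a constant factor and a power of the invertible element $1+e_1\theta$, the kernel $Z_\theta^{-n-1}$ equals $\partial_y^{n+1}\log(Z_\theta/d)$. After $n+1$ integrations by parts, the inner part is at most
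\[
C_nd^{-n-1}\ell^{-q}\int_{|x-y|\le d/4}\big(1+\big|\log(|Z|/d)\big|\big)\,dy\le C_nd^{-n}\ell^{-q}.
\]
This is comparable to the part $|x-y|\le d/4$ of the integral in \eqref{green1}.

For the last assertion, take $\kappa=0$ in the definition of $e$. The kernel $P_\tau(x_\theta-y_\theta)$ is $\tau/\pi$ times the product of $Z_\theta^{-1}$ and its conjugate, so its norm is at most $4P_\tau(x-y)$.
\end{proof}

For $q=\frac12$ we have
\begin{equation}\label{green2}
\int\frac{\ell(s,y)^{-1/2}\,dy}{(\tau+d+|x-y|)^{n+1}}\le C_n\,\ell^{-1/2}(\tau+d)^{-n}.
\end{equation}
This is clear on the set $\ell(s,y)\ge\ell/2$. On its complement, $\tau+|x-y|\ge\ell/2\ge(\tau+d)/4$, and the numerator has integral $O(\ell^{1/2})$.

\begin{lemma}\label{lem-in}
For $i=1,2$ and $j\ge0$, with $\ell=\ell(t,x)$,
\[
[\partial_x^jU_i(t)]_{2r_0\ell}(x)\le C_j\eps_0\,t\,\ell^{-2-j},\qquad[\partial_x^j\partial_tU_i(t)]_{2r_0\ell}(x)\le C_j\eps_0\,\ell^{-2-j}.
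\]
\end{lemma}

\begin{proof}
By \eqref{gevrey} and neutrality, both $u=E_0$ and $u=j_0$ satisfy $[u]_{4r_0\jp y}(y)\les\eps_0\jp y^{-4}$. Apply Lemma \ref{lem-green} with $s=1$, $q=4$ and $r=4r_0$. Since $P_{t-1}*\jp\cdot^{-4}\les P_t$, we get $[P_{t-1}*u]_{4r_0\ell}\les\eps_0t\ell^{-2}$, and \eqref{G3} handles its derivatives. With $\kappa=\frac12$, \eqref{green1} gives $[\partial_x^n\Gamma_{t-1}*u]_{2r_0\ell}\le C_n\eps_0\ell^{-1-n}$ for $n\ge1$. Now use \eqref{CR}.
\end{proof}

\section{Nonlinear framework}\label{sec-frame}

\subsection{Characteristics}

Call a continuous field $E$ \emph{admissible} if $|\partial_x^nE|\le C_{n,T}\jp x^{-3/2-n}$ on $[1,T]\times\RR$, for all $n$ and $T$. Given such a field, let $F=\mu+f$ solve the first equation of \eqref{VP} with data \eqref{data}. We do not impose the Poisson equation yet. If $\ddot X=E(s,X)$ with $(X,\dot X)(t)=(x,v)$, then
\begin{equation}\label{f}
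f(t,x,v)=f_0(X(1),v-I)+\mu(v-I)-\mu(v),\qquad I=\int_1^tE(s,X(s))\,ds .
\end{equation}
The linear response of the background is
\begin{equation}\label{flin}
f^{lin}(t,x,v)=-\mu'(v)\int_1^tE(s,x-(t-s)v)\,ds .
\end{equation}
For $t\le T$, the trajectory stays within a bounded distance of the line $x-(t-s)v$, and its $x$-derivatives are bounded. The integral of $\jp\cdot^{-3/2}$ along that line is $O(\jp v^{-1})$ in $L^\infty_x$ and $O(1)$ in $L^1_x$. Therefore
\begin{equation}\label{qual}
\|\partial_x^nf(t,\cdot,v)\|_{L^q}+\|\partial_x^nf^{lin}(t,\cdot,v)\|_{L^q}\le C_{n,T}\jp v^{-4+1/q},\qquad1\le q\le\infty .
\end{equation}

\subsection{A closed nonlinear formulation}

For a weight $\chi(v)$, define
\[
m_\chi=\int\chi(v)\,(f-f^{lin})\,dv,
\]
and write $m_0,m_1,m_2$ for $\chi=1,v,v^2$. By \eqref{qual}, these three moments belong to $W^{n,4}(\RR)$ for every $n$, so $|\partial_x|$ acts on them. Since $(\partial_t+v\partial_x)(f-f^{lin})=-E\partial_vf$,
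\begin{equation}\label{momeq}
\partial_tm_\chi+\partial_xm_{v\chi}=E\int\chi'f\,dv
\end{equation}
whenever $\chi$ is affine, or smooth with compact support. Set
\begin{equation}\label{source}
\mathcal S[E]=\big(m_2-m_0-\tfrac12E^2,\ -2m_1\big).
\end{equation}

\begin{lemma}\label{lem-closed}
Suppose that $E=E[S]$ is admissible and that $S=\mathcal S[E]$. Then $(F,E)$ solves \eqref{VP}.
\end{lemma}

\begin{proof}
Let $\rho=\int f\,dv$. An integration by parts in $v$ gives
\[
\rho-m_0=\int f^{lin}\,dv=-\partial_x\int_1^t(t-s)P_{t-s}*E(s)\,ds ,
\]
so $\cB^2(\rho-m_0)=-\partial_xE$. By \eqref{momeq}, $\partial_tm_0=-\partial_xm_1$ and $\partial_tm_1=-\partial_xm_2+E\rho$. Hence
\[
\cB^2\rho+\partial_xE=\partial_x\big(\partial_x(m_2-m_0)-2|\partial_x|m_1-E\rho\big).
\]
Subtract the $x$-derivative of \eqref{wave}. The defect $\Delta=\rho-\partial_xE$ solves $\cB^2\Delta=-\partial_x(E\Delta)$ with zero Cauchy data, that is,
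\[
\Delta(t)=-\int_1^t(t-s)\,\partial_xP_{t-s}*(E\Delta)(s)\,ds .
\]
Since $\tau\|\partial_xP_\tau\|_{L^1}$ is constant, Gronwall's lemma in $L^\infty$ gives $\Delta=0$.
\end{proof}

\section{Nonlinear iterative scheme}\label{sec-iter}

\subsection{The iteration space}

For $\eps\ge\eps_0$, let $\cX$ be the set of continuous pairs $S=(S_1,S_2)$ on $[1,\infty)\times\RR$ that are smooth in $x$ and satisfy
\begin{equation}\label{X}
[S_i(t)]_{r(t)\ell(t,x)}(x)\le\eps\,\omega(t,x),\qquad i=1,2 .
\end{equation}
This set is convex and closed under locally uniform convergence.

\subsection{The main estimates}

The first proposition, proved in Section \ref{sec-split}, describes the field generated by an element of $\cX$. Its proof uses only Section \ref{sec-lin}.

\begin{proposition}\label{prop-field}
Let $S\in\cX$ and $E=E[S]$. Then, with $\ell=\ell(t,x)$ and $\omega=\omega(t,x)$,
\begin{equation}\label{E1}
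|\partial_x^nE|\le C_n\eps\,t^{1/2}\ell^{-3/2-n},\qquad|\partial_tE|\les\eps,\qquad[E]_{r(t)\ell}\les\eps\,\omega\log2t .
\end{equation}
For every $p\ge1$ there is a decomposition $E=\partial_tW_p+R_p$ with the following property. Let $0<\kappa\le1$, and put
\[
d=\kappa^\sigma\ell,\qquad\Lambda=\min(d^{-1},d^{-1/2}),\qquad L=\log\Big(2+\frac t{1+d}\Big).
\]
Then, for $j=0,1$, with all brackets taken at radius $(1-\kappa)r(t)\ell$, and uniformly in $p$ and $\kappa$,
\begin{align}
[\partial_x^jR_p]+p\,[\partial_x^{j+1}W_p]&\les\eps\,\omega L\,\Lambda^j\min(1,p/d),\label{E2}\\
[\partial_x^jW_p]&\les\eps\,\omega L\,\Lambda^j\min(1,t/d)\,\mathbf 1_{t\ge p}.\label{E3}
\end{align}
\end{proposition}

In particular, $E[S]$ is admissible. The second proposition is proved in Sections \ref{sec-char} and \ref{sec-mom}.

\begin{proposition}\label{prop-mom}
Let $\eps$ be small, $S\in\cX$ and $E=E[S]$. Then
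\begin{equation}\label{M1}
[m_k(t)]_{r(t)\ell(t,x)}(x)\les(\eps_0+\eps^2)\,\omega(t,x),\qquad k=0,1,2 .
\end{equation}
In addition, for every $\chi\in C^1$ with $|\chi|+\jp v|\chi'|\le\jp v^{2+1/50}$,
\begin{equation}\label{M2}
|m_\chi(t,x)|\les\eps\,t^{-1},\qquad\int\jp v|f(t,x,v)|\,dv\les\eps\,t^{-1/2}.
\end{equation}
\end{proposition}

The third, proved in Section \ref{sec-lead}, shows that the source does not contribute to the leading oscillation.

\begin{proposition}\label{prop-lead}
If moreover $S=\mathcal S[E]$, then $\|E(t)-E^{in}(t)\|_{L^\infty}\les\eps\,t^{-1-\delta}$.
\end{proposition}

\subsection{Proof of Theorem \ref{thm}}

By \eqref{G1} and \eqref{E1}, $[E^2]_{r(t)\ell}\les\eps^2\omega^2\log^22t\les\eps^2\omega$. Together with \eqref{M1}, this shows that $\mathcal S[E[S]]$ satisfies \eqref{X} with $C(\eps_0+\eps^2)$ in place of $\eps$, for some $C\ge1$. Take $\eps=2C\eps_0$ and $\eps_0$ small. Then $S\mapsto\mathcal S[E[S]]$ maps $\cX$ into itself.

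By \eqref{E1}, the fields $E[S]$ are uniformly Lipschitz. Hence $f$ and $f^{lin}$ are locally Lipschitz in $(t,x,v)$ and satisfy \eqref{qual}, uniformly for $S\in\cX$. So the image of the map is equicontinuous, and relatively compact for locally uniform convergence. The map is continuous by dominated convergence, because $\sin\tau\,K_\tau$ is integrable on $(0,T)\times\RR$ and the characteristics depend continuously on the field. The Schauder--Tychonoff theorem gives a fixed point. By Lemma \ref{lem-closed} it solves \eqref{VP}, and \eqref{decay} follows from \eqref{E1}.

Next, $P_{t-1}*u=P_t\int u+O(\eps_0t^{-2})$ for $u=E_0$ and $u=j_0$, and $\partial_xQ_{t-1}*E_0=O(\eps_0t^{-2})$. Since $\int E_0\,dx=-\iint xf_0\,dx\,dv$, formula \eqref{Ein} gives $E^{in}=a(t)P_t+O(\eps_0t^{-2})$. Proposition \ref{prop-lead} then yields \eqref{asympt}.

Finally, consider any solution in the uniqueness class. By \eqref{f}, $|f|\le C_T\jp v^{-3}$, and $f\to0$ as $|x|\to\infty$. The continuity equation and the condition at infinity give
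\[
E(t)=E_0-\int_1^t\int vf\,dv\,ds .
\]
For two such solutions, \eqref{f} gives $|f-\tilde f|\le C_T\jp v^{-3}\int_1^t\|E-\tilde E\|_{L^\infty}\,ds$. Gronwall's lemma shows that they coincide. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Take $p=\kappa=1$ in Proposition \ref{prop-field}, and write $W=W_1$ and $R=R_1$. Then
\begin{equation}\label{WR}
|\partial_x^jW|\les\eps_0t^{-1-j}\quad(j\le2),\qquad|\partial_x^jR|\les\eps_0t^{-2-j}\quad(j\le1).
\end{equation}
By \eqref{key}, the derivative of $V-W(t,X)$ is $O(\eps_0\jp Vt^{-2})$. So $V$ converges, and $X/t\to V_\infty$. Since $\frac d{dt}(X-tV)=-tE(t,X)$, \eqref{notfree} follows from \eqref{asympt}. Applying \eqref{key} along the ray $X=sv$ gives the convergence of the integral and the bounds on $\mathsf V$ and $\mathsf X$.

Along characteristics, $\partial_xF$ has derivative $-\partial_xE\,\partial_vF$, and $\partial_vF$ has derivative $-\partial_xF$. For small $\eps_0$ we have $|\partial_xE|\le(8t)^{-2}$. Gronwall's lemma, applied to $|\partial_xF|+|\partial_vF|/(8t)$, gives
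\begin{equation}\label{gradF}
|\partial_xF|+t^{-1}|\partial_vF|\les t^{1/8}.
\end{equation}
Let $(x,v)$ lie in a compact set, and put
\[
\xi=x+\mathsf X(t,v),\qquad\eta=\mathsf V(t,v)+W(t,\xi)-W(t,tv).
\]
Since $|\xi-tv|\les\log2t$, \eqref{WR} gives $\dot\xi-\eta=\mathsf V-\eta=O(\eps_0t^{-2}\log2t)$ and
\[
\dot\eta-E(t,\xi)=R(t,tv)-R(t,\xi)+\mathsf V\,\partial_xW(t,\xi)-v\,\partial_xW(t,tv)=O(\eps_0t^{-3}\log2t).
\]
By the Vlasov equation and \eqref{gradF}, $\frac d{dt}F(t,\xi,\eta)=O(\eps_0t^{-15/8}\log2t)$. Also $F(t,\xi,\eta)-F(t,\xi,\mathsf V)=O(\eps_0t^{-7/8}\log2t)$. The corollary follows.
\end{proof}

\section{Characteristics}\label{sec-char}

In this section and the next, $E=E[S]$ with $S\in\cX$, and $\eps$ is small. We set $E=0$ for $0\le s<1$, so that trajectories continue by free flight down to $s=0$. We fix $t>1$ and $x\in\RR$.

\subsection{Trajectories with fixed end points}

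\begin{lemma}\label{lem-twopoint}
For each $w\in\RR$, exactly one solution of $\ddot X=E(s,X)$ satisfies $X(0)=x-tw$ and $X(t)=x$. It is smooth in $(x,w)$, and $w\mapsto v=\dot X(t)$ is an increasing diffeomorphism of $\RR$.
\end{lemma}

\begin{proof}
By \eqref{E1}, $|\partial_xE|\le C\eps s^{-2}$. For $J(0)=0$, Hardy's inequality then gives
\begin{equation}\label{hardy}
\int_0^t\big(\dot J^2+\partial_xE(s,X)J^2\big)\,ds\ge\frac12\int_0^t\dot J^2\,ds .
\end{equation}
So no nonzero solution of $\ddot J=\partial_xE\,J$ vanishes at both $0$ and $t$. Hence the map from $v=\dot X(t)$ to $X(0)$ has nonvanishing derivative. It differs from $x-tv$ by a bounded function, so it is a decreasing diffeomorphism.
\end{proof}

Now fix $w$ as well. The straight line with the same end points is $X^0(s)=x-(t-s)w$. We write
\[
x_0=x-tw,\qquad p=\jp w,\qquad b=1+\frac{|x_0|}p,\qquad h(s)=1-\frac st .
\]
We abbreviate $\ell(s,X^0(s))$ and $\omega(s,X^0(s))$ to $\ell(s)$ and $\omega(s)$. Let $\vartheta(s)$ be the angle between the vectors $(s,X^0(s))$ and $(t,x)$. Then
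\begin{equation}\label{angle}
|\sin\vartheta(s)|=\frac{|x_0|(t-s)}{\ell(s)\ell(t)},\qquad\text{and we set}\qquad D(s)=\ell(s)\big(h(s)+\sin^2\vartheta(s)\big).
\end{equation}
The quantity $D(s)$ will measure the Gevrey radius that is left unused at time $s$.

\subsection{Integrals along straight lines}

For $1\le s\le t$, define
\[
G(s)=\omega(s)\ell(s)^{8\delta}\min\Big(1,\frac p{D(s)}\Big),\qquad H(s)=\omega(s)\ell(s)^{8\delta}\min\Big(1,\frac s{D(s)}\Big)\mathbf 1_{s\ge p},
\]
and
\begin{equation}\label{beta}
\beta(s)=p^{-1/3}(b+s)^{-3/5}+p^{-1/50}\,\omega(t,x)^{1/2}.
\end{equation}
The function $\beta$ is nonincreasing, and $\beta(s)\les s^{-1/2}$.

\begin{lemma}\label{lem-line}
For $1\le s\le t$,
\begin{equation}\label{line1}
H(s)+\int_s^tG\,h^{-\delta}\,ds'\les\beta(s).
\end{equation}
Moreover
\begin{equation}\label{line2}
\int_\RR p^{-1+1/50}\beta(1)^2\,dw\les\omega(t,x).
\end{equation}
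\end{lemma}

\begin{proof}
The point $(s,X^0(s))$ moves with speed $p$. Hence $\ell(s)\ge\max(s,p|s-s_*|)$ for some $s_*\in\RR$. If $1\le s\le b/4$, then $\ell(s)\ge|x_0|-ps\ge pb/2$. In particular, $\ell(s)\gtrsim b+s$ for all $s\ge1$.

\medskip\noindent\emph{Times up to $t/2$.}
Here $h\ge\frac12$ and $D\ge\ell/2$. Where $H\ne0$ we have $\ell\ge s\ge p$, so
\[
H\les\ell^{-1+8\delta}\les p^{-1/3}(b+s)^{-3/5}.
\]
Next, $G\les p^{2/3}s^{-1/2}\ell^{-\alpha}$ with $\alpha=\frac76-8\delta>1$. The range $s'\le b/4$ contributes at most $Cp^{2/3}(pb)^{-\alpha}b^{1/2}\les p^{-1/3}b^{1/2-\alpha}$. On a dyadic interval $[T,2T]$ we have $\int\ell^{-\alpha}\,ds'\les p^{-1}T^{1-\alpha}$, so this interval contributes at most $Cp^{-1/3}T^{1/2-\alpha}$. Sum over $T\gtrsim b+s$, and use $\alpha-\frac12\ge\frac35$. This gives the first term of \eqref{beta}.

\medskip\noindent\emph{Times after $t/2$.}
Put $\lambda=\ell(s)/t\ge\frac12$, $\lambda_0=\ell(t)/t$ and $z=ph$. Then
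\begin{equation}\label{late}
\omega(s)\approx t^{-1}\lambda^{-1/2},\qquad\lambda_0\le\lambda+z,\qquad\lambda\gtrsim1+|z-z_*|
\end{equation}
for some $z_*\in\RR$. The second term of \eqref{beta} is $\beta_1=p^{-1/50}\lambda_0^{-1/4}t^{-1/2}$. Since $\lambda_0\les p\lambda$, and $p\le t$ where $H\neq0$,
\[
H\les t^{-1+8\delta}p^{1/4}\lambda_0^{-1/4}\,\mathbf 1_{p\le t}\les\beta_1 .
\]
It remains to bound
\[
\mathcal I=t^{8\delta}\int_0^{1/2}\lambda^{-1/2+8\delta}\min(1,p/D)\,h^{-\delta}\,dh .
\]

If $|x_0|\le pt/4$, then $\lambda\approx\lambda_0\approx p$ and $p/D\les(th)^{-1}$. Using $\min(1,p/D)\le(p/D)^{2/3}$, we get $\mathcal I\les p^{-1/2+8\delta}t^{-2/3+8\delta}\les\beta_1$.

If $|x_0|\ge pt/4$, we use the angle. By \eqref{angle} and \eqref{late},
\[
|\sin\vartheta|\ge\frac z{4\lambda(\lambda+z)}\gtrsim\lambda^{-2}\min(z,1).
\]
Therefore
\[
D\ge t\lambda\,h^{11/12}|\sin\vartheta|^{1/6}\gtrsim t\,\lambda^{2/3}(z/p)^{11/12}\min(z,1)^{1/6}.
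\]
Now use $\min(1,p/D)\le(p/D)^{0.51}$ and $dh=dz/p$. The power of $t$ is $8\delta-0.51<-\frac12$. The power of $p$ is $0.51\cdot\frac{23}{12}+\delta-1<-\frac1{50}$. We obtain
\[
\mathcal I\les t^{-1/2}p^{-1/50}\int_0^{p/2}\lambda^{-0.83}z^{-0.46}(1+z^{-0.1})\,dz .
\]
Multiply the last integral by $\lambda_0^{1/4}\le\lambda^{1/4}+z^{1/4}$. The part $z\le1$ stays bounded. For $z\ge1$, the integrand becomes at most a constant times
\[
\lambda^{-0.58}z^{-0.46}+\lambda^{-0.83}z^{-0.21}\les\lambda^{-1.04}+z^{-1.04},
\]
whose integral is bounded by \eqref{late}. Hence $\mathcal I\les\beta_1$, and \eqref{line1} is proved.

\medskip\noindent\emph{Proof of \eqref{line2}.}
The term $\beta_1$ contributes $\omega(t,x)\int p^{-1-1/50}\,dw$. For the other term, it suffices to show that
\[
\int p^{-8/5}b^{-6/5}\,dw\les t^{-1}\lambda_0^{-1/2}=\omega(t,x),\qquad\text{where }\lambda_0=\jp{x/t}.
\]
On $|w-x/t|\le\lambda_0/2$ we have $p\approx\lambda_0$, and the integral is at most $C\lambda_0^{-8/5}\cdot\lambda_0/t$. Elsewhere $|w-x/t|\gtrsim\lambda_0+p$, so $b^{-1}\les t^{-1}p/(\lambda_0+p)\le t^{-1}(p/\lambda_0)^{1/2}$. Since $p^{-11/10}$ is integrable, the bound follows.
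\end{proof}

\subsection{Integrated electric fields}

Apply \eqref{deform} with $e=r(t)(t,x)/\ell(t,x)$. The line $X^0$ becomes
\begin{equation}\label{linetheta}
\begin{gathered}
X^0_\theta(s)=x_\theta-(t-s)w_\theta,\\
x_\theta=x+\theta\,r(t)\ell(t,x),\qquad w_\theta=w+\theta(e_0+e_1w).
\end{gathered}
\end{equation}
We have $\|X^0_\theta(s)-X^0(s)\|=r(t)\ell(s)|\cos\vartheta(s)|$ and $\|w_\theta-w\|\le2r_0p$.

Fix a small constant $c_0>0$. Let $\mathcal Y$ be the convex set of Lipschitz paths $Y:[0,t]\to\fA$, with real coefficients, such that
\[
Y(0)=Y(t)=0,\qquad\|\dot Y(s)\|\le c_0\jp s^{-1/2}.
\]

\begin{proposition}\label{prop-int}
Let $Y\in\mathcal Y$ and $X=X^0_\theta+Y$. For $1\le s\le t$,
\begin{equation}\label{int1}
\Big\|\int_s^tE(s',X)\,ds'\Big\|\les\eps\,\beta(s).
\end{equation}
If $J:[0,t]\to\fA$ is Lipschitz and $J(0)=J(t)=0$, then
\begin{equation}\label{int2}
\Big\|\int_s^t\partial_xE(s',X)\,J\,ds'\Big\|\les\eps\,h(s)^\delta\beta(s)\,\sup\|\dot J\| .
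\end{equation}
\end{proposition}

\begin{proof}
We first compute the unused radius at a time $1\le s<t$. Since $1-(1-h)^\delta\ge\delta h$,
\[
r(s)-r(t)|\cos\vartheta|\gtrsim s^{-\delta}h+\sin^2\vartheta .
\]
Also $\|Y(s)\|\les c_0s^{1/2}h\le c_0s^{-\delta}D$. For small $c_0$, it follows that $\ell(s,\bar X)\approx\ell(s)$ and
\[
\|X-\bar X\|\le(1-\kappa)\,r(s)\,\ell(s,\bar X),\qquad\kappa=c\,s^{-\delta}D/\ell,\]
with a fixed small $c>0$. By \eqref{G2}, we may apply Proposition \ref{prop-field} at the point $(s,\bar X)$, with this $\kappa$ and with $p=\jp w$.

The corresponding parameters satisfy $d\gtrsim\ell^{-3\delta}D^\sigma$ and $L\les\ell^\delta$. For $A\ge1$ we have $\min(1,A/D^\sigma)\le\min(1,A/D)$. Hence
\[
\min(1,p/d)\les\ell^{3\delta}\min(1,p/D),\qquad\min(1,s/d)\les\ell^{3\delta}\min(1,s/D).
\]
Moreover $\Lambda\le d^{-(1-\delta)/\sigma}\les\ell^{3\delta}(\ell h)^{-1+\delta}$, so that $\Lambda\,sh\les\ell^{4\delta}h^\delta$. Finally, $\|\dot X\|\les p$. With all functions evaluated at $(s,X)$, \eqref{E2} and \eqref{E3} become
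\begin{align}
\|R_p\|+p\|\partial_xW_p\|&\les\eps G,&\|W_p\|&\les\eps H,\label{along1}\\
sh\big(\|\partial_xR_p\|+p\|\partial_x^2W_p\|\big)&\les\eps h^\delta G,&sh\,\|\partial_xW_p\|&\les\eps h^\delta H .\label{along2}
\end{align}
The bound on $W_p$ also holds at $s=t$, by letting $\kappa\to0$ in \eqref{E3}.

Integrating \eqref{key} and using \eqref{along1} and \eqref{line1}, we obtain \eqref{int1}. For \eqref{int2}, write
\[
\partial_xE\,J=\frac d{ds}\big(\partial_xW_p\,J\big)-\partial_xW_p\,\dot J+\big(\partial_xR_p-\dot X\,\partial_x^2W_p\big)J .
\]
Since $\|J(s)\|\le2sh\sup\|\dot J\|$, the integral over $[s,t]$ is at most
\[
C\eps\Big(h(s)^\delta H(s)+\int_s^tG\,ds'\Big)\sup\|\dot J\| .
\]
As $h$ is decreasing, \eqref{line1} gives the result.
\end{proof}

\subsection{Velocity description}

Consider the trajectory $X$ of Lemma \ref{lem-twopoint} with parameters $(x_\theta,w_\theta)$, as a function of $\theta$. Put
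\[
v=\dot X(t),\qquad I=\int_1^tE(s,X)\,ds,\qquad I^0=\int_1^tE(s,X^0_\theta)\,ds,\qquad\beta=\beta(1).
\]

\begin{proposition}\label{prop-vel}
The series $Y=X-X^0_\theta$ belongs to $\mathcal Y$, and
\begin{equation}\label{vel}
\sup\|\dot Y\|+\|v-w_\theta\|+\|I\|\les\eps\beta,\qquad\|I-I^0\|\les\eps^2\beta^2 .
\end{equation}
\end{proposition}

\begin{proof}
The boundary value problem for $Y$ is equivalent to $Y(0)=0$ and
\begin{equation}\label{bvp}
\dot Y(s)=\frac1t\int_0^tI_Y(s')\,ds'-I_Y(s),\qquad I_Y(s)=\int_s^tE(s',X^0_\theta+Y)\,ds' .
\end{equation}
Let $Y\in\mathcal Y$. By \eqref{int1}, the right side has norm at most $C\eps\min(\beta,\jp s^{-1/2})$. So \eqref{bvp} defines a map of $\mathcal Y$ into itself. The mean value formula and \eqref{int2} give
\begin{equation}\label{lip}
\|I_{Y}(s)-I_{\tilde Y}(s)\|\les\eps\beta\,\sup\big\|\dot Y-\dot{\tilde Y}\big\|,\qquad Y,\tilde Y\in\mathcal Y .
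\end{equation}
Hence the map is a contraction.

The constant term of its fixed point gives the real trajectory at $\theta=0$, by Lemma \ref{lem-twopoint}. Each higher coefficient solves a linear Dirichlet problem whose source depends on the lower ones, and this problem has a unique solution by \eqref{hardy}. The fixed point is therefore the Taylor series of $X-X^0_\theta$. This proves the first bound in \eqref{vel}. The second is \eqref{lip} with $\tilde Y=0$.
\end{proof}

\subsection{Jacobian description}

Let $\cJ$ be the Jacobian $\partial v/\partial w$ of Lemma \ref{lem-twopoint}, evaluated at $(x_\theta,w_\theta)$.

\begin{proposition}\label{prop-jac}
We have $\|\cJ-1\|\les\eps\beta$.
\end{proposition}

\begin{proof}
Let $J$ solve $\ddot J=\partial_xE(s,X)J$ with $J(0)=0$ and $J(t)=t$. The function $\partial_wX$ solves the same equation, with values $-t$ at $s=0$ and $0$ at $s=t$. Their Wronskian is constant, so $\cJ=\dot J(0)$.

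Write $J=s+\mathcal TJ$, where $\mathcal TJ$ has second derivative $\partial_xE\,J$ and vanishes at both ends. On $\fA$-valued paths with $J(0)=0$, use the norm $N(J)=\sup h^{1-\delta}\|\dot J\|$. Then $\|J(s)\|\les sN(J)$. The path $hJ$ vanishes at both ends, and its derivative is $O(N(J))$. By \eqref{int2},
\[
B(s):=\int_s^t\partial_xE\;hJ\,ds'\qquad\text{satisfies}\qquad\|B(s)\|\les\eps\beta\,h(s)^\delta N(J).
\]
Next,
\[
\frac d{ds}\mathcal TJ(s)=-\frac{B(s)}{h(s)}+\int_0^s\frac{B(s')}{t\,h(s')^2}\,ds' .
\]
Indeed, both sides equal $-B(0)$ at $s=0$ and have derivative $\partial_xE\,J$. It follows that $N(\mathcal TJ)\les\eps\beta N(J)$. The Neumann series therefore converges. By \eqref{hardy}, its sum is the Taylor series of $J$, and $N(J-s)\les\eps\beta$. Evaluate at $s=0$.
\end{proof}

\section{Density decay estimates}\label{sec-mom}

We prove Proposition \ref{prop-mom}. By continuity, we may assume $t>1$.

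\subsection{Structure of nonlinear interaction}

Let $\chi(v)=v^k$ with $k\le2$. The left side of \eqref{M1} is $\|m_\chi(t,x_\theta)\|$. In the integral of \eqref{f}, change variables from $v$ to the average velocity, using Lemma \ref{lem-twopoint}. Then substitute $w\mapsto w_\theta$, both there and in the integral of \eqref{flin}. For small real $\theta$, this gives
\begin{equation}\label{formula}
m_\chi(t,x_\theta)=(1+e_1\theta)\int_\RR(A_0+A_1+A_2)\,dw,
\end{equation}
where
\begin{align*}
A_0&=\chi(v)\,f_0(X(1),v-I)\,\cJ,\\
A_1&=\chi(v)\big(\mu(v-I)-\mu(v)+\mu'(v)I\big)\cJ,\\
A_2&=(\chi\mu')(w_\theta)\,I^0-(\chi\mu')(v)\,I\,\cJ .
\end{align*}

We may differentiate \eqref{formula} under the integral sign. To see this, fix $t$ and let $\theta$ be small. We have $|\partial_\theta X^0_\theta|\le C_t\jp{X^0_\theta}$, and $E$ is admissible. By \eqref{hardy} and induction, every $\theta$-derivative of $Y$, $\dot Y$ and $\cJ$ is bounded uniformly in $w$, and every $\theta$-derivative of $I$ and $I^0$ is $O(1/p)$. So every $\theta$-derivative of the integrand is $O(p^{-2})$. It therefore suffices to integrate the norms $\|A_i\|$ in $w$.

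\subsection{Contribution from the initial data}

Put $y=x-(t-1)w$. Then $\|X^0_\theta(1)-y\|\le2r_0\jp y$. By \eqref{vel}, the series $X(1)$ and $v-I$ are within $O(\eps)$ of $X^0_\theta(1)$ and $w_\theta$. So each of these two series $A$ satisfies $\|A-\bar A\|\le3r_0\jp{\bar A}$. Since $3r_0M<1$, \eqref{gevrey} and \eqref{G2} give
\[
\|A_0\|\les\eps_0\,p^{-3}\jp y^{-5}.
\]
For $t\le2$, use $\jp x\les p\jp y$. For $t\ge2$, use $\jp{x/t}\les p\jp y$ and integrate in $y$. In both cases,
\begin{equation}\label{A0}
\int\|A_0\|\,dw\les\eps_0\,\ell(t,x)^{-1}\le\eps_0\,\omega(t,x).
\end{equation}

\subsection{Contribution from the background}

We have $|\mu^{(n)}(v)|\le(n+1)!\,\jp v^{-2-n}$. Hence $\|\mu^{(j)}(A)\|\les p^{-2-j}$ for $j\le2$ and every real series $A$ within $O(\eps)$ of $w_\theta$. Taylor's formula and Propositions \ref{prop-vel} and \ref{prop-jac} give $\|A_1\|\les p^{-2}\eps^2\beta^2$. Next,
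\[
-A_2=(\chi\mu')(w_\theta)\big((I-I^0)+I(\cJ-1)\big)+\big((\chi\mu')(v)-(\chi\mu')(w_\theta)\big)I\cJ .
\]
The same two propositions give $\|A_2\|\les p^{-1}\eps^2\beta^2$. By \eqref{line2},
\[
\int\big(\|A_1\|+\|A_2\|\big)\,dw\les\eps^2\omega(t,x).
\]
With \eqref{A0}, this proves \eqref{M1}.

For \eqref{M2}, use \eqref{formula} at $\theta=0$ only. Then one derivative of $\chi$ suffices, and each bound is multiplied by $p^{1/50}$. The integral of $A_0$ is still $O(\eps_0/t)$, and \eqref{line2} allows this factor in $A_1$ and $A_2$. Finally, by the same change of variables, \eqref{line2} and the Cauchy--Schwarz inequality,
\[
\int\jp v|f|\,dv\les\eps_0t^{-1}+\eps\int p^{-2}\beta\,dw\les\eps\,t^{-1/2}.
\]
This completes the proof of Proposition \ref{prop-mom}. \qed

\section{Decay of the oscillatory field}\label{sec-field}

\subsection{Proof of Proposition \ref{prop-field}}\label{sec-split}

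Brackets are taken at the point $x$ and at radius $(1-\kappa)r(t)\ell$. We write $\tau=t-s$. Since $r(s)\ge r(t)$, Lemma \ref{lem-green}, \eqref{green2} and \eqref{CR} give
\begin{equation}\label{K}
\big[\partial_x^j\partial_\tau^iK_\tau*S(s)\big]\le C_{i,j}\,\eps\,(s\ell)^{-1/2}(\tau+d)^{-1-i-j}.
\end{equation}
If $\phi\ge0$ is nonincreasing, Chebyshev's integral inequality gives
\begin{equation}\label{cheb}
\int_1^t(s\ell)^{-1/2}\phi(t-s)\,ds\le2\,\omega\int_0^t\phi(\tau)\,d\tau .
\end{equation}
We also use $|\sin\tau|/(\tau+d)\le2/(1+\tau+d)$.

With $\kappa=1$, so that $d=\ell$, these facts and Lemma \ref{lem-in} give the first two bounds in \eqref{E1}. For general $\kappa$, they bound the integral in \eqref{green} by $C\eps\,\omega\log(1+t)$. Letting $\kappa\to0$ gives the third bound.

Let $\zeta:\RR\to[0,1]$ be smooth, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$. Put
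\[
W^{in}=\sin(t-1)\,U_1-\cos(t-1)\,U_2,
\]
and define
\[
W_p=\zeta(t/p)\,W^{in}-\int_1^t\cos\tau\;\zeta(\tau/p)\,K_\tau*S(s)\,ds .
\]
This vanishes for $t\le p$. Then $R_p=E-\partial_tW_p$ is the sum of
\begin{align*}
R^{in}&=E^{in}-\partial_t\big(\zeta(t/p)W^{in}\big),\\
R^{new}&=\int_1^t\sin\tau\,\big(1-\zeta(\tau/p)\big)K_\tau*S(s)\,ds,\\
R^{old}&=\int_1^t\cos\tau\;\partial_\tau\big(\zeta(\tau/p)K_\tau\big)*S(s)\,ds .
\end{align*}

\subsubsection*{Terms from the data.}
The difference $E^{in}-\partial_tW^{in}$ involves only $\partial_tU_1$ and $\partial_tU_2$. The terms created by the cutoff are supported in $t\le2p$. By Lemma \ref{lem-in}, the data contribute
\[
O\big(\eps_0\min(p,t)\,\ell^{-2-j}\big)\ \text{ to \eqref{E2}},\qquad O\big(\eps_0\,t\,\ell^{-2-j}\big)\ \text{ to \eqref{E3}}.
\]
These are acceptable, because $d\le\ell$, $\ell^{-1}\le\omega$ and $\ell^{-1}\le\Lambda$.

\subsubsection*{Old waves.}
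For $\tau\ge p$, we may replace $\tau+d$ by $p+\tau+d$ in \eqref{K}. Let $W^{old}$ be the integral term in $W_p$. By \eqref{cheb},
\[
[\partial_x^jR^{old}]+p\,[\partial_x^{j+1}W^{old}]\les\eps\,\omega\,p\,(p+d)^{-1-j}\le\eps\,\omega\,\Lambda^j\min(1,p/d),
\]
and
\[
[\partial_x^jW^{old}]\les\eps\,\omega\,(1+d)^{-j}\int_0^t\frac{d\tau}{1+\tau+d}\les\eps\,\omega\,\Lambda^jL\min(1,t/d).
\]

\subsubsection*{New waves.}
Again by \eqref{K} and \eqref{cheb},
\[
[\partial_x^jR^{new}]\les\eps\,\omega\int_0^{2\min(p,t)}\frac{d\tau}{(1+\tau+d)(\tau+d)^j}.
\]
For $j=0$, the integral is at most $CL\min(1,p/d)$. For $j=1$ and $d\ge1$, we gain the factor $d^{-1}=\Lambda$. For $j=1$ and $d\le1$, the integral is at most $C\log(2/d)\les\Lambda$, and $\min(1,p/d)=1$. This proves \eqref{E2} and \eqref{E3}. \qed

\subsection{Proof of Proposition \ref{prop-lead}}\label{sec-lead}

We show that the source varies too slowly in time to resonate with $\sin(t-s)$. We may assume $t\ge4$. By \eqref{K} with $\kappa=1$, the integrand in \eqref{green} is $O(\eps s^{-1/2}t^{-3/2})$. So the times $s\le\sqrt t$ and $s\ge t-\sqrt t$ contribute $O(\eps t^{-5/4})$.

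On the remaining interval, we use $\|\partial_x^n\Gamma_\tau\|_{L^1}\les\tau^{-n}$ for $n=1,2$ and $\Gamma\in\{P,Q\}$. The term $E^2=O(\eps^2s^{-2})$ in \eqref{source} contributes $O(\eps^2t^{-3/2})$. The other terms have the form
\[
\mathcal E_\chi=\int_{\sqrt t}^{t-\sqrt t}\sin(t-s)\,\partial_x\Gamma_{t-s}*m_\chi(s)\,ds,\qquad\chi\in\{1,v,v^2\}.
\]
Let $N=t^{1/4}$ and $\chi_N(v)=\chi(v)(1-\zeta(|v|/N))$. By \eqref{M2}, at time $s$,
\[
|m_{\chi-\chi_N}|\les\frac{\eps}{N^{1/50}s},\qquad|m_{\chi_N}|\les\frac\eps s,\qquad|m_{v\chi_N}|\les\frac{\eps N}s,\qquad\Big|E\int\chi_N'f\,dv\Big|\les\frac{\eps^2}{s^{3/2}} .
\]
The first bound gives $|\mathcal E_{\chi-\chi_N}|\les\eps\,t^{-1-1/200}\log t$.

In $\mathcal E_{\chi_N}$, write $\sin(t-s)=\partial_s\cos(t-s)$, integrate by parts, and use \eqref{CR} and \eqref{momeq}. We get
\[
|\mathcal E_{\chi_N}|\les\eps\,t^{-3/2}+\eps\int_{\sqrt t}^{t-\sqrt t}\Big(\frac N{(t-s)^2s}+\frac1{(t-s)s^{3/2}}\Big)ds\les\eps\,t^{-5/4}.
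\]
Since $\delta<1/200$, the proposition follows. \qed

\appendix

\section{Gevrey series}\label{app}

These facts are classical \cite{LW}, and we include the short proofs.

Inequality \eqref{G1} follows from the Leibniz rule and $\binom nk\le\binom nk^\sigma$.

Let $B_1,\dots,B_k\in\fA$ have no constant term. If $n_1+\dots+n_k=n$ with all $n_i\ge1$, the multinomial coefficient $m=n!/(n_1!\cdots n_k!)$ is at least $k!$. Hence
\[
\frac m{n!^\sigma}=\frac{m^{1-\sigma}}{(n_1!\cdots n_k!)^\sigma}\le\frac{k!^{1-\sigma}}{(n_1!\cdots n_k!)^\sigma},
\]
and so $\|B_1\cdots B_k\|\le k!^{1-\sigma}\|B_1\|\cdots\|B_k\|$. Inserting this into
\[
u(A)=\sum_k\frac{u^{(k)}(\bar A)}{k!}(A-\bar A)^k
\]
gives \eqref{G2}. The case of two variables follows in the same way, using $(j+k)!\ge j!\,k!$.

Finally,
\[
[u^{(k)}]_{(1-\kappa)R}\le R^{-k}\,[u]_R\,\sup_{n\ge0}\,(1-\kappa)^n(n+k)^{k\sigma},
\]
and the supremum is at most $C_k\kappa^{-k\sigma}$. This is \eqref{G3}.

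\end{document}
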